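# On the Nirenberg problem on spheres: existence and infinitely many solutions in a non-perturbative setting

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a positive Morse function on $\mathbb S^n$ whose Laplacian does not vanish at its critical points. We show that the level sets of the functional of the Nirenberg problem carry a commutative product with divided powers, and we draw two consequences. For $n\ge5$, $K$ is a conformal scalar curvature as soon as one critical point with negative Laplacian creates a homology class whose lifetime is less than the energy of the cheapest bubble. For $n\ge7$, an explicit integral form of this condition gives infinitely many solutions, with unbounded energies. We assume no symmetry, no bound on $\max K/\min K$, no index formula and no non-degeneracy of the solutions.

## 1. Introduction and main results

Nirenberg's problem asks which functions $K$ on the round sphere $(\mathbb S^n,g_0)$ are scalar curvatures of metrics conformal to $g_0$. For $n\ge3$, up to a normalizing constant, one has to solve
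$$(\mathcal N_K)\qquad L_{g_0}u=Ku^{p},\quad u>0\quad\text{on }\mathbb S^n,$$
where $L_{g_0}=-\Delta+n(n-2)/4$. Throughout the paper
$$p=\frac{n+2}{n-2},\qquad \kappa=\frac{n-2}2,$$
and we make the generic assumption

**(H1)** $K$ is smooth and positive, its critical points are non-degenerate, and $\Delta K\neq0$ at each of them.

We set $\mathcal K^\infty=\{y:\nabla K(y)=0,\ \Delta K(y)<0\}$, $m=\#\mathcal K^\infty$ and $\iota(y)=n-\text{Morse index}(K,y)$.

Not every such $K$ is admissible [KW]. Index counting criteria are available on $\mathbb S^3$ and $\mathbb S^4$ [BC2, BCCH, Li]. For $n\ge5$, the existence theorems for Morse functions without symmetry rest on closeness to a constant, on pinching conditions, or on information about flow lines [CY, AB, Ba2, CX, MM2]. In particular, Malchiodi and Mayer [MM2] find a solution if $m\ge2$ and $K_{\max}/K_{\min}\le(3/2)^{1/(n-2)}$. Under an index condition they can replace $3/2$ by $2$.

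Infinitely many solutions were found for certain rotationally symmetric $K$ by Chen and Lin [CL] and by Wei and Yan [WY]. Without symmetry, Ahmedou, Ben Ayed and El Mehdi [ABE2] obtain any given number $N$ of solutions if $n\ge7$, $m\ge2$, all solutions are non-degenerate, and $K_{\max}/K_{\min}<1+\varepsilon_N$. Our purpose is to leave this perturbative setting, and to obtain infinitely many solutions for one fixed $K$.

The solutions of $(\mathcal N_K)$ are the nonzero critical points of the energy
$$I_K(u)=\frac12\|u\|^2-\frac1{p+1}\int_{\mathbb S^n}Ku_+^{p+1},\qquad \|u\|^2=\int_{\mathbb S^n}uL_{g_0}u .$$
We write $I_{K,\tau}$ for the subcritical functional, in which $p$ is replaced by $p-\tau$. Compactness is lost along the bubbles
$$\delta_{a,\lambda}(x)=(n(n-2))^{\kappa/2}\Big(\frac{\lambda}{2+(\lambda^2-1)(1-\cos d(x,a))}\Big)^{\kappa},\qquad a\in\mathbb S^n,\ \lambda\ge1 .$$
We identify $(a,\lambda)$ with the point $\zeta=\frac{\lambda-1}{\lambda+1}a$ of the unit ball $B\subset\mathbb R^{n+1}$. Let $S_n=\|\delta_\zeta\|^2=\int\delta_\zeta^{p+1}$ and
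$$\hat K(\zeta)=\frac1{S_n}\int K\delta_\zeta^{p+1},\qquad c(\zeta)=\max_{s\ge0}I_K(s\delta_\zeta)=\frac{S_n}n\hat K(\zeta)^{-\kappa}.$$
The function $c$ extends continuously to $\overline B$, with $c=\frac{S_n}nK^{-\kappa}$ on $\mathbb S^n$. Its minimum
$$c_0=\frac{S_n}nK_{\max}^{-\kappa}$$
is the energy of the cheapest bubble.

All chains are singular chains with coefficients in $\mathbb Z_2$.

**Definition 1.1.** Let $y\in\mathcal K^\infty$ and $A_y=\{x\in\mathbb S^n:K(x)\ge K(y)\}$. A reduced cycle $Z$ of dimension $\iota(y)$ in $A_y$ is *born at $y$* if its class in the critical group $H_{\iota(y)}(A_y,A_y\setminus\{y\})\cong\mathbb Z_2$ is not zero. The *lifetime* of $y$ is
$$\ell(y)=\inf\big\{\max_Wc-c(y)\ :\ W\text{ is a chain in }\overline B\text{ and }\partial W\text{ is born at }y\big\}\in[0,\infty].$$

For instance, if $y$ is a local maximum and $y'\neq y$ satisfies $K(y')\ge K(y)$, then $y+y'$ is born at $y$. Any path from $y$ to $y'$ can then serve as $W$.

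**Theorem 1.2.** *Let $n\ge5$ and let $K$ satisfy (H1). If $\ell(y)<c_0$ for some $y\in\mathcal K^\infty$, then $(\mathcal N_K)$ has a solution.*

Replacing the maximum of $c-c(y)$ by a weighted mean gives infinitely many solutions. We put $d_Z(x)=\sin\min\{\operatorname{dist}(x,\operatorname{supp}Z),\pi/2\}$.

**Theorem 1.3.** *Let $n\ge7$ and let $K$ satisfy (H1). Assume that a cycle $Z$ born at some $y\in\mathcal K^\infty$ satisfies*
$$\Big(\frac n{n-2}\Big)^{n/2}\frac1{|\mathbb S^n|}\int_{\{K<K(y)\}}\frac{K^{-\kappa}-K(y)^{-\kappa}}{d_Z^{\,n}}\ <\ K_{\max}^{-\kappa}.\tag{1.1}$$
*Then $(\mathcal N_K)$ has infinitely many solutions. More precisely, for every large integer $k$ there is a solution $u_k$ with*
$$k\,c(y)-\sum_{y'\in\mathcal K^\infty}c(y')\ \le\ I_K(u_k)\ <\ k\,c(y)+c_0 .$$

The lifetime alone also bounds the number of solutions from below.

**Theorem 1.4.** *Let $n\ge7$, $N\ge1$, and let $K$ satisfy (H1). If $N\ell(y)<c_0$ for some $y\in\mathcal K^\infty$, then $(\mathcal N_K)$ has at least $2^{-m}(N+1)-1$ solutions.*

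For local maxima, the hypotheses can be stated without homology.

**Corollary 1.5.** *Let $K$ satisfy (H1). Let $y$ be a local maximum of $K$, and let $y'\ne y$ satisfy $K(y')\ge K(y)$.*

*(i) If $n\ge5$ and $K^{-\kappa}<K(y)^{-\kappa}+K_{\max}^{-\kappa}$ along some path from $y$ to $y'$, then $(\mathcal N_K)$ has a solution. Such a path exists if $K_{\max}/K_{\min}\le2^{2/(n-2)}$.*

*(ii) If $n\ge7$ and*
$$\Big(\frac n{n-2}\Big)^{n/2}\frac1{|\mathbb S^n|}\int_{\mathbb S^n}\big(K(x)^{-\kappa}-K(y)^{-\kappa}\big)_+\Big(\frac{|y-y'|}{|x-y|\,|x-y'|}\Big)^ndx<K_{\max}^{-\kappa},$$
*then $(\mathcal N_K)$ has infinitely many solutions.*

On the sphere, the method also improves both pinching constants of [MM2] quoted above.

**Corollary 1.6.** *Let $n\ge5$ and let $K$ satisfy (H1) with $m\ge2$. If $K_{\max}/K_{\min}\le\big(\frac{3+\sqrt5}2\big)^{1/(n-2)}$, then $(\mathcal N_K)$ has a solution.*

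**Remark 1.7.**

- Theorems 1.2–1.4 allow $K_{\max}/K_{\min}$ to be arbitrarily large.
- If $y$ and $y'$ are both local maxima, the integral in Corollary 1.5 (ii) is at most $C(n)\|\nabla^2K^{-\kappa}\|_\infty|y-y'|^2$. Thus two local maxima which are close in this sense force infinitely many solutions.
- On $\mathbb S^7\subset\mathbb R^8$, every $K$ satisfying (H1) and $1-\frac1{20}(1-x_8^2)\le K\le1$ has infinitely many solutions. Indeed, let $Z$ be the pair of poles. Then $K^{-5/2}-1\le0.14\,d_Z^2$ and the mean of $d_Z^{-5}$ is $32/(5\pi)$, so the left side of (1.1) is less than $0.93$.
- Some quantitative hypothesis is to be expected. There are rotationally symmetric functions, with local maxima at both poles, for which no solution exists [Bi].
- Under an index condition, a weaker pinching than in Corollary 1.6 is stated in [CX]. The footnote to Theorem 1 of [MM2] records a reservation about its proof.
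- Theorem 1.4 does not cover every case of [ABE2], because it needs a point at which a cycle is born. We do not know whether $\ell(y)<c_0$ alone gives infinitely many solutions for $n\ge7$.

The idea of the proofs is as follows. The energy is subadditive for the operation $u\oplus v=\sqrt{u^2+v^2}$. Chains of nonnegative functions therefore form a commutative algebra, filtered by the energy, in which divided powers exist. Since blow-up points are simple, the points of $\mathcal K^\infty$ act in this algebra as exterior generators. A short lifetime makes one of these generators a boundary $\partial T$ at low cost. If there were no solution, a divided square would then produce a class whose life is shorter than the shortest one. For multiplicity we use all the divided powers of $T$. Under (1.1), the $k$-th one exceeds the level $k\,c(y)$ by less than $c_0$, uniformly in $k$, and this forces a critical level near $k\,c(y)$.

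Several ingredients are borrowed. The inequality behind subadditivity is the classical convexity of $\rho\mapsto\int|\nabla\sqrt\rho|^2$ [BBL]. Divided powers on chains go back to Cartan [Ca]. Adding bubbles to cycles is the idea of Bahri and Coron [BC1], and cycles that become trivial in a superlevel set of $K$ appear in [AB]. Lifetimes come from persistent homology, and their interplay with power operations is used in symplectic dynamics [Sh]. The description of subcritical blow-up is taken from [MM1, ABE1].

The paper is organized as follows. Section 2 constructs the product, and Section 3 computes it at the critical levels. Section 4 treats the simpler framework in which no solution exists, and proves the existence results. Section 5 proves the multiplicity results.

## 2. A product on the level sets of the Euler–Lagrange functional

Let $X=\{u\in H^1(\mathbb S^n):u\ge0\}$ and $X^a=\{u\in X:I_K(u)<a\}$. The *level* of a chain $z$ in $X$ is $|z|=\max_{\operatorname{supp}z}I_K$. The zero chain has level $-\infty$.

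**Lemma 2.1.** *The operation $u\oplus v=\sqrt{u^2+v^2}$ on $X$ is continuous, associative and commutative, with unit $0$. It satisfies $\|u\oplus v\|^2\le\|u\|^2+\|v\|^2$ and*
$$I_K(u\oplus v)\le I_K(u)+I_K(v).$$

**Proof.** We have $\nabla(u\oplus v)=(u\nabla u+v\nabla v)/(u\oplus v)$ where $u\oplus v>0$. Elsewhere all three gradients vanish almost everywhere. Hence $|\nabla(u\oplus v)|^2\le|\nabla u|^2+|\nabla v|^2$, and continuity follows by dominated convergence. Finally $(u\oplus v)^{p+1}\ge u^{p+1}+v^{p+1}$. ∎

Recall that $\Delta^q\times\Delta^{q'}$ is triangulated by the monotone lattice paths from $(0,0)$ to $(q,q')$. This defines the Eilenberg–Zilber cross product of chains. Composing it with $\oplus$, we obtain a product $zz'$ of chains in $X$. It is associative and commutative, and its unit $\mathbf 1$ is the point $0\in X$. Moreover
$$\partial(zz')=(\partial z)z'+z\,\partial z',\qquad \operatorname{supp}(zz')\subset\operatorname{supp}z\oplus\operatorname{supp}z',\qquad |zz'|\le|z|+|z'|.\tag{2.1}$$

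**Lemma 2.2.** *Let $z$ be a chain of dimension $q$ in $X$. If $q\ge1$, then $z^2=0$. If $q\ge2$, there is a chain $\gamma(z)$ of dimension $2q$, supported in $\operatorname{supp}z\oplus\operatorname{supp}z$, with*
$$\partial\gamma(z)=z\,\partial z .$$

**Proof.** Write $z=\sum\sigma_i$. Then $z^2=\sum_{i,j,\pi}(\sigma_i\oplus\sigma_j)\circ\pi$, where $\pi$ runs over the paths from $(0,0)$ to $(q,q)$. Exchanging $i$ with $j$ and reflecting $\pi$ in the diagonal does not change the term. This involution has no fixed point if $q\ge1$, so $z^2=0$.

Let $\gamma(z)$ be the same sum, restricted to the paths whose first step is horizontal. An interior face of the triangulation is a path with one diagonal step, and it belongs to two simplices. These have the same first step, and their contributions to $\partial\gamma(z)$ cancel, unless the face begins with the step $(0,0)\to(1,1)$. For $q\ge2$ the reflection acts freely on the faces of this last kind, so they cancel as well.

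The remaining faces lie in $\partial(\Delta^q\times\Delta^q)$. They contain exactly one member of each pair of mirror faces. The same is true of the faces in $\Delta^q\times\partial\Delta^q$, so their sum is $z\,\partial z$. ∎

**Lemma 2.3.** *Let $T$ be a chain of dimension at least $2$ in $X$. There are chains $w_0=\mathbf 1,w_1,w_2,\dots$ such that*
$$\partial w_k=(\partial T)\,w_{k-1},\qquad \operatorname{supp}w_k\subset\{u_1\oplus\dots\oplus u_k:u_i\in\operatorname{supp}T\}.$$

**Proof.** Put $T_0=T$ and $T_{j+1}=\gamma(T_j)$. For $k=\sum_{j\in J}2^j$, let $w_k=\prod_{j\in J}T_j$. By induction $\partial T_j=(\partial T)T_0\cdots T_{j-1}$. In the Leibniz expansion of $\partial w_k$, the term with $j=\min J$ is $(\partial T)w_{k-1}$. Every other term contains $T_{\min J}^2=0$. ∎

## 3. Topological contribution of the critical points at infinity

A *pair* is $P=(\omega,S)$, where $\omega$ is either $0$ or a solution of $(\mathcal N_K)$, and $S\subset\mathcal K^\infty$ may be empty. Its energy is
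$$E_P=I_K(\omega)+\sum_{y\in S}c(y).$$
We denote by $\mathcal E$ the set of all these energies. We use the following description of subcritical solutions.

**Lemma 3.1 ([MM1, ABE1]).** *Assume (H1). Assume also that either $n\ge7$, or $n\ge5$ and $(\mathcal N_K)$ has no solution. Let $u_\tau$, $\tau\to0$, be critical points of $I_{K,\tau}$ with bounded energy. Along a subsequence there is a pair $P=(\omega,S)$ such that $I_{K,\tau}(u_\tau)\to E_P$ and*
$$u_\tau=\omega+\sum_{y\in S}K(y)^{-\kappa/2}\delta_{a_y,\lambda_y}+o(1)\ \text{ in }H^1,\qquad a_y\to y,\quad\lambda_y\to\infty .$$
*If $\omega$ is zero or non-degenerate, then for small $\tau$ there is exactly one critical point of this form, and it is non-degenerate.*

For $S\neq\emptyset$, this is [MM1, Theorem 1] when $\omega=0$, and [ABE1, Theorems 1.1 and 1.2] when $\omega\ne0$. For $S=\emptyset$ it is the implicit function theorem.

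In the rest of this section we are in one of the following situations, and all levels considered are less than $\bar E$.

**(A)** $n\ge5$, $(\mathcal N_K)$ has no solution, and $\bar E=\infty$.

**(B)** $n\ge7$, $\bar E<\infty$, and the solutions with energy at most $\bar E$ are non-degenerate and finite in number.

**Lemma 3.2.** *For $a<b$ we have $\dim H_*(X^b,X^a)\le\#\{P:a\le E_P<b\}$.*

**Proof.** The homotopy $u_+-tu_-$ allows us to replace $X$ by $H^1$. Since chains have compact support, we may lower $a$ and $b$ slightly and assume $a,b\notin\mathcal E$. The function $q\mapsto(s^q-1)/q$ is nondecreasing for every $s\ge0$. Therefore
$$I_{K,\tau}+\Big(\frac1{p+1-\tau}-\frac1{p+1}\Big)\int K$$
decreases to $I_K$ as $\tau\downarrow0$. Its open sublevel sets increase to those of $I_K$, so $H_*(X^b,X^a)$ is the direct limit of the corresponding subcritical groups. The functional $I_{K,\tau}$ satisfies the Palais–Smale condition. The Morse inequalities and Lemma 3.1 give the bound for small $\tau$, and the bound passes to the limit. ∎

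Thus $H_*(X^b,X^a)=0$ whenever $[a,b)\cap\mathcal E=\emptyset$. We define
$$\mathcal H_E=H_*(X^{E+\eta},X^E)\cong H_*(X^{E+\eta},X^{E-\eta'}),\qquad \eta,\eta'>0\text{ small}.$$
A chain $z$ *represents* a class of $\mathcal H_E$ if $|\partial z|<E$ and $(E,|z|]\cap\mathcal E=\emptyset$. Without changing its class or its boundary, we can then arrange that $|z|<E+\eta$, for any given $\eta>0$. Taking $\eta<\eta'$ in (2.1), we obtain an associative and commutative product $\mathcal H_E\otimes\mathcal H_{E'}\to\mathcal H_{E+E'}$.

To compute this product we attach a linear form to each pair $P=(\omega,S)$. For small $r>0$, let $V_P$ be the set of functions
$$u=\omega+\sum_{y\in S}\alpha_y\delta_{a_y,\lambda_y}+v$$
such that $v$ is orthogonal to the $\delta_{a_y,\lambda_y}$ and to their derivatives in $a_y,\lambda_y$, and
$$\|v\|,\quad \lambda_y^{-1},\quad d(a_y,y),\quad|\alpha_y-\hat K(a_y,\lambda_y)^{-\kappa/2}|\quad\text{are all less than }r .$$
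By [BC1, Proposition 7], applied to $u-\omega$, the set $V_P$ is open, and the parameters are unique and continuous in $u$. For small $r$, the finitely many sets $V_P$ with $E_P<\bar E$ are disjoint, because $\omega$ and $S$ are determined by the weak limit and the concentration points as $r\to0$.

Near $y\in\mathcal K^\infty$ choose Morse coordinates $(\pi_y,\pi_y^+)$ on $\mathbb S^n$, with $\pi_y$ valued in $\mathbb R^{\iota(y)}$, such that
$$c(a)=c(y)-|\pi_ya|^2+|\pi_y^+a|^2 .$$
Let $\pi_\omega$ be the orthogonal projection onto the negative space of $I_K''(\omega)$. Define $\Psi_P:V_P\to\mathbb R^{q}$, $q=q(P)$, by
$$\Psi_P(u)=\Big(\pi_\omega v,\ \big(\alpha_y-\hat K(a_y,\lambda_y)^{-\kappa/2},\ \pi_ya_y\big)_{y\in S}\Big).$$

**Lemma 3.3.** *There is $\underline c>0$ such that, if $r$ is small and $\Psi_P(u)=0$, then*
$$I_K(u)\ge E_P+\underline c\,\Big(\|v\|^2+\sum_{y\in S}\big(\lambda_y^{-2}+d(a_y,y)^2\big)\Big).$$

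**Proof.** Write $U=u-v$, $\delta_y=\delta_{a_y,\lambda_y}$ and $\mu=\max\lambda_y^{-1}$, with $\mu=0$ if $S=\emptyset$. The symbol $o$ refers to $r\to0$.

The interaction of two bubbles is $O(\mu^{n-2})$. The interaction of a bubble with $\omega$ is $O(\mu^\kappa)$, and it is present only if $n\ge7$, that is, $\kappa>2$. By the choice of the $\alpha_y$,
$$I_K(U)=I_K(\omega)+\sum_{y\in S}c(a_y,\lambda_y)+o(\mu^2).$$
Next,
$$L_{g_0}U-KU^p=\sum_{y\in S}\alpha_y^p\big(\hat K(a_y,\lambda_y)-K\big)\delta_y^p-K\Big(U^p-\omega^p-\sum_{y\in S}\alpha_y^p\delta_y^p\Big).$$
In $L^{2n/(n+2)}$, the first sum is $O(r\mu)$, since $\nabla K(y)=0$. The last term is $O(\mu^\kappa)$ if $\omega=0$. If $\omega\ne0$ it is bounded by $C\sum\delta_y^{p/2}$, whose norm is $O(\mu^{(n+2)/4}|\log\mu|)$. Hence $\|\nabla I_K(U)\|=o(\mu)$.

Since $\pi_\omega v=0$, we have $I_K''(U)(v,v)\ge C^{-1}\|v\|^2$; see [Ba1, Proposition 3.1] for $\omega=0$ and [ABE1, Section 2] for $\omega\neq0$. Taylor's formula now gives
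$$I_K(u)\ge I_K(\omega)+\sum_{y\in S}c(a_y,\lambda_y)+C^{-1}\|v\|^2-o(\mu^2).$$
Finally,
$$\hat K(a,\lambda)=K(a)+\frac{2\,\Delta K(a)}{(n-2)\lambda^2}+o(\lambda^{-2}).$$
The lemma follows, because $\Delta K(y)<0$ and $\pi_ya_y=0$. ∎

Fix such an $r$, and let $E=E_P$ and $Y_P=\Psi_P^{-1}(0)\cap X^{E+\eta}$. By Lemma 3.3, $Y_P$ does not meet $X^E$. For small $\eta$ it is also closed in $X^{E+\eta}$. Indeed, on $Y_P$ the four quantities in the definition of $V_P$ are less than $r/2$, and $\lambda_y$ stays bounded along a strongly convergent sequence. Excision and $\Psi_P$ therefore define a linear form
$$\chi_P:\mathcal H_E\to H_*(X^{E+\eta},X^{E+\eta}\setminus Y_P)\to H_*(\mathbb R^q,\mathbb R^q\setminus\{0\})=\mathbb Z_2 .$$
On a representative of level less than $E+\eta$, it is the local degree mod $2$ of $\Psi_P$. In particular it vanishes if the representative has no point of energy $\ge E$ in $V_P$.

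We now define classes. Let $0<r'\ll r$. The disc of radius $r'$ centred at $\omega$, in the direction of the negative space of $I_K''(\omega)$, lies in $X$. It represents a class $[\omega]\in\mathcal H_{I_K(\omega)}$, and $[0]$ is the unit. For $y\in\mathcal K^\infty$ consider the disc
$$D_{y,\lambda}=\{\alpha\delta_{a,\lambda}:\ |\alpha-K(y)^{-\kappa/2}|\le r',\ |\pi_ya|\le r',\ \pi_y^+a=0\}.$$
As $\lambda\to\infty$, the energy on this disc converges uniformly to $S_n\big(\frac{\alpha^2}2-K(a)\frac{\alpha^{p+1}}{p+1}\big)$. This function reaches its maximum $c(y)$ only at the centre. So
$$|D_{y,\lambda}|\to c(y),\qquad\limsup|\partial D_{y,\lambda}|<c(y).\tag{3.1}$$
For large $\lambda$ these discs represent one class $e_y\in\mathcal H_{c(y)}$, of degree $\iota(y)+1$. By Lemma 2.2, $e_y^2=0$. We write $e_S=\prod_{y\in S}e_y$.

**Proposition 3.4.** *The classes $[\omega]e_S$ with $E_{(\omega,S)}=E$ form a basis of $\mathcal H_E$, and the forms $\chi_P$ are the dual basis.*

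**Proof.** Let $P=(\omega,S)$. The class $[\omega]e_S$ is represented by the product of the discs, whose points are
$$u=(\omega+\xi)\oplus\bigoplus_{y\in S}\alpha_y\delta_{a_y,\lambda}.$$
As $\lambda\to\infty$, $u$ differs from the ordinary sum of these functions by $o(1)$ in $H^1$, uniformly in the parameters. To see this, use the formula for the gradient in Lemma 2.1, whose coefficients lie in $[0,1]$. If $\omega\neq0$, the coefficient of $\nabla(\omega+\xi)$ tends to $1$ away from the points $a_y$. The coefficient of $\nabla(\alpha_y\delta_{a_y,\lambda})$ tends to $1$ on $B(a_y,R/\lambda)$, for every $R$.

The product of the discs therefore lies in $V_P$, and on it $\Psi_P$ converges uniformly to
$$\big(\xi,(\alpha_y-K(a_y)^{-\kappa/2},\pi_ya_y)_{y\in S}\big).$$
This map has degree one. Hence $\chi_P([\omega]e_S)=1$, and $\chi_{P'}([\omega]e_S)=0$ for $P'\ne P$. The classes are thus independent, and they span by Lemma 3.2. ∎

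We next bring in the cycles of Definition 1.1. Let $W$ be a chain in $\overline B$ whose boundary $Z$ is born at $y$. Let $\bar s>K(y)^{-\kappa/2}$ be such that
$$\sup\{I_K(\bar s\delta_{t\zeta}):\ \zeta\in\operatorname{supp}W,\ 0\le t<1\}<c(y).\tag{3.2}$$
Every large $\bar s$ has this property. We denote by $T_t$ the image of the chain $[0,\bar s]\times W$ under $(s,\zeta)\mapsto s\delta_{t\zeta}$. It has dimension $\iota(y)+2$.

**Lemma 3.5.** *As $t\to1$ we have $|T_t|\le\max_Wc+o(1)$ and $|\partial T_t|\le c(y)+o(1)$. For $t$ close to $1$, the class $e\in\mathcal H_{c(y)}$ of $\partial T_t$ is the sum of $e_y$ and of some classes $e_{y'}$ with $y'\neq y$. In particular $e\ne0$, and the sequences*
$$\mathcal H_{E-c(y)}\xrightarrow{\ e\ }\mathcal H_E\xrightarrow{\ e\ }\mathcal H_{E+c(y)}\tag{3.3}$$
*are exact.*

**Proof.** The bounds follow from $I_K(s\delta_\zeta)\le c(\zeta)$, the continuity of $c$ on $\overline B$, and (3.2).

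The points of $\partial T_t$ with energy $\ge c(y)$ are concentrated single bubbles $s\delta_{ta}$, with $a\in\operatorname{supp}Z$. Hence $\chi_P(e)=0$ unless $P=(0,\{y'\})$ for some $y'$. For $P=(0,\{y\})$ we have
$$\Psi_P(s\delta_{ta})=(s-\hat K(ta)^{-\kappa/2},\pi_ya).$$
Near $y$ the set $A_y$ is the cone $|\pi_y^+a|\le|\pi_ya|$, and $\pi_y$ maps the critical group isomorphically onto $H_{\iota(y)}(\mathbb R^{\iota(y)},\mathbb R^{\iota(y)}\setminus\{0\})$. As $Z$ is born at $y$, we get $\chi_P(e)=1$.

Let $h$ be the linear map which sends $[\omega]e_S$ to $[\omega]e_{S\setminus\{y\}}$ if $y\in S$, and to $0$ otherwise. On the basis one checks that $e\,h(g)+h(eg)=g$. This proves exactness. ∎

## 4. Proof of Theorem 1.2: the framework without solutions

In this section we assume that $n\ge5$ and that $(\mathcal N_K)$ has no solution, so we are in situation (A). The main step is to show that every class is then long-lived.

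**Proposition 4.1.** *(i) For every $\eta>0$, each class of $\mathcal H_E$ has a representative $z$ with $|\partial z|<E-c_0+\eta$.*

*(ii) If $\partial z$ represents a nonzero class of $\mathcal H_E$, then $|z|\ge E+c_0$.*

**Proof.** For $y\in\mathcal K^\infty$, let $t_y\in[-\infty,c(y))$ be the infimum of $|\partial z|$ over the representatives $z$ of $e_y$. Put
$$\ell_*=\min_{y\in\mathcal K^\infty}(c(y)-t_y),\qquad\ell=\min(\ell_*,c_0).$$
We first prove (i) and (ii) with $\ell$ in place of $c_0$, and then show that $\ell=c_0$.

*Step 1.* By (2.1), assertion (i) with $\ell$ passes from the classes $e_y$ to their products and sums. By Proposition 3.4 it holds for all classes.

*Step 2.* Let $0\ne g\in\mathcal H_E$. Let $E'$ be the infimum of $|z|$ over the chains $z$ such that $\partial z$ represents $g$, and suppose that $E'<E+\ell$. Since $g\neq0$, the interval $(E,|z|]$ meets $\mathcal E$ for each such $z$, whereas $(E,|\partial z|]$ does not. As $\mathcal E$ is finite, it follows that $|\partial z|<E'$.

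So a chain $z$ with $|z|$ close to $E'$ represents a class of $\mathcal H_{E'}$, possibly zero. By Step 1 this class has a representative $z'$ with $|\partial z'|<E$. Up to a boundary, $z+z'$ equals a chain $z''$ with $|z''|<E'$. But $\partial z''=\partial z+\partial z'$ represents $g$, which contradicts the definition of $E'$. This proves (ii) with $\ell$.

*Step 3.* Suppose that $\ell<c_0$. Choose $y$ with $c(y)-t_y=\ell$, and write $t=t_y$, so that $0<t<c(y)$. Let $z$ represent $e_y$, with $|\partial z|$ close to $t$. The cycle $\partial z$ represents a class $g\in\mathcal H_t$. We have $g\neq0$; otherwise, adding to $z$ a chain of level close to $t$ would bring $|\partial z|$ below $t$.

By Proposition 3.4, $g$ is a sum of classes $e_S$ with $\sum_{y'\in S}c(y')=t$. These sets $S$ are not empty, because $t>0$. Thus $g$ has positive degree, and $\dim z\ge2$. They do not contain $y$, because $t<c(y)$. Thus
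$$e_y\,g\neq0\quad\text{in }\mathcal H_{c(y)+t}.\tag{4.1}$$

Using (3.1), fix a small $\eta'>0$ such that $\partial z$, and $\partial D_{y,\lambda}$ for all large $\lambda$, lie in $X^{c(y)-\eta'}$. After adding a boundary to $z$, we may assume that
$$z=D_{y,\lambda}+z_1,\qquad|z_1|<c(y)-\eta',$$
with $\lambda$ as large as we wish. The chain $\gamma(z)$ has level at most $2c(y)+o(1)$ as $\lambda\to\infty$. Its boundary $z\,\partial z$ represents the class (4.1), and has level less than $2c(y)$. So $\gamma(z)$ represents a class of $\mathcal H_{2c(y)}$.

We claim that this class is zero. By Lemma 2.1, a point of $\gamma(z)$ with energy $\ge2c(y)$ belongs to $D_{y,\lambda}\oplus D_{y,\lambda}$. For large $\lambda$ it has almost no $L^{p+1}$ mass near the points of $\mathcal K^\infty\setminus\{y\}$. On the other hand, if $E_{(0,S)}=2c(y)$, then $S$ contains a point different from $y$, and every element of $V_{(0,S)}$ has a definite mass near that point. Hence all the forms $\chi_P$ vanish on $\gamma(z)$, and the claim follows from Proposition 3.4.

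Consequently $z\,\partial z=\partial z'$ for a chain $z'$ with $|z'|<2c(y)$. But Step 2 and (4.1) give
$$|z'|\ge c(y)+t+\ell=2c(y).$$
This contradiction shows that $\ell=c_0$. ∎

**Proof of Theorem 1.2.** Suppose that there is no solution. Choose $W$ as in Definition 1.1, with $\max_Wc<c(y)+c_0$. By Lemma 3.5, for $t$ close to $1$ the cycle $\partial T_t$ represents a nonzero class of $\mathcal H_{c(y)}$, and $|T_t|<c(y)+c_0$. This contradicts Proposition 4.1 (ii). ∎

**Proof of Corollary 1.5 (i).** Take the path as $W$ in Theorem 1.2. If $K_{\max}/K_{\min}\le2^{2/(n-2)}$, any path avoiding the finitely many minimum points of $K$ satisfies $K^{-\kappa}<2K_{\max}^{-\kappa}$, and is therefore admissible. ∎

**Proof of Corollary 1.6.** Let $\rho=(K_{\max}/K_{\min})^\kappa$. The hypothesis means that $\rho(\rho-1)\le1$; in particular $\rho<2$. Suppose that there is no solution. Fix a global maximum of $K$, and let $y$ be another point of $\mathcal K^\infty$. By Corollary 1.5 (i), $y$ is not a local maximum, so $e_y$ has degree at least $2$. As $y$ is not a minimum, $c(y)<\rho c_0$.

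For small $\eta>0$, put $b=c(y)+\eta$ and $a=b-c_0>0$. Then $\rho a<c(y)$. By Proposition 4.1 (i), $e_y$ is represented by a relative cycle $z$ of $(X^b,X^a)$. Since $I_{K_{\max}}\le I_K$, it is also a relative cycle of $(\{I_{K_{\max}}<b\},\{I_{K_{\max}}<a\})$.

For constant curvature, the subcritical functional has only two critical points, namely $0$ and a positive constant [BV]. They are non-degenerate, with indices $0$ and $1$. By the argument of Lemma 3.2, $z$ is therefore null-homologous in this last pair. Moreover
$$I_K(\sqrt\rho\,u)\le I_{K_{\min}}(\sqrt\rho\,u)=\rho\,I_{K_{\max}}(u),\qquad I_K(su)\le s^2I_K(u)\quad(s\ge1).$$
The first inequality shows that $\sqrt\rho\,z$ is null-homologous in $(X^{\rho b},X^{\rho a})$. The second shows that it is homologous to $z$ there. Thus $e_y$ is represented by the boundary of a chain in $X^{\rho b}$, and Proposition 4.1 (ii) yields $\rho b\ge c(y)+c_0$. Letting $\eta\to0$, we get
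$$(\rho-1)c(y)\ge c_0>c(y)/\rho,$$
a contradiction. ∎

## 5. Proof of the multiplicity theorems in the general case

From now on $n\ge7$. Both theorems will follow from the next proposition, in which solutions may be degenerate.

**Proposition 5.1.** *Let $y,W,\bar s,T_t$ be as in Lemma 3.5. Let $k\ge1$ and $0\le D<c_0$. Assume that, as $t\to1$,*
$$I_K(u_1\oplus\dots\oplus u_i)\le i\,c(y)+D+o(1)\qquad\text{for }i\le k,\ \ u_1,\dots,u_i\in\operatorname{supp}T_t .\tag{5.1}$$
*Then $\mathcal E$ meets the interval $[k\,c(y),\,k\,c(y)+D]$.*

**Proof in the non-degenerate case.** Write $c=c(y)$, and assume (B) with $\bar E=(k+2)c$. Suppose that the conclusion fails. Then there are $\sigma_0<0$ and $\beta\in(D,c_0)$ such that
$$\mathcal E\cap[kc+\sigma_0,kc+\beta]=\emptyset .\tag{5.2}$$
Call $\sigma<c_0$ *critical* if $ic+\sigma\in\mathcal E$ for some $0\le i\le k$. There are finitely many critical numbers. Moving $\sigma_0$ and $\beta$ slightly, choose non-critical numbers $\sigma_0<\sigma_1<\dots<\sigma_J=\beta$ with at most one critical number between any two consecutive ones.

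Let $\eta>0$ be small compared with all the gaps involved. Fix $t$ close to $1$, and put $T=T_t$. Then $|\partial T|<c+\eta$, and by (5.1) the chains of Lemma 2.3 satisfy $|w_i|<ic+\beta$ for $i\le k$. Define
$$F_j=\bigoplus_{i=0}^kC_*\big(X^{i(c+\eta)+\sigma_j}\big),\qquad d(z_0,\dots,z_k)=\big(\partial z_i+(\partial T)z_{i-1}\big)_{0\le i\le k},$$
with $z_{-1}=0$. By (2.1), $d$ preserves each $F_j$. Since $(\partial T)^2=0$, we have $d^2=0$.

We claim that $F_j/F_{j-1}$ is acyclic. Filter it by the index $i$. If $(\sigma_{j-1},\sigma_j)$ contains no critical number, the first page of the spectral sequence is zero. If it contains a critical number $\sigma$, this page is
$$0\to\mathcal H_\sigma\xrightarrow{\ e\ }\mathcal H_{c+\sigma}\xrightarrow{\ e\ }\cdots\xrightarrow{\ e\ }\mathcal H_{kc+\sigma}\to0 .$$
Here $\mathcal H_{\sigma-c}=0$, because $\sigma<c_0\le c$, and $\mathcal H_{kc+\sigma}=0$ by (5.2). So the sequence is exact by (3.3). This proves the claim, and it follows that $F_J/F_0$ is acyclic.

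By Lemma 2.3, $(w_0,\dots,w_k)$ is a cycle of $F_J$. It is therefore a boundary modulo $F_0$. Its component with $i=0$ gives
$$\mathbf 1=\partial z+z',\qquad|z|<\beta<c_0,\quad|z'|<0 .$$
Hence a path in $X^{c_0}$ joins $0$ to a function of negative energy. This is impossible. Indeed, the sharp Sobolev inequality gives $I_K\ge0$ on the ball $\|u\|^2\le nc_0$, and $I_K\ge c_0$ on its boundary. ∎

To remove non-degeneracy, we need compactness at bounded energy when $K$ varies. We obtain it from the balancing conditions used in [Ba1, ABE1].

**Lemma 5.2.** *Let $n\ge7$, let $K$ satisfy (H1), and let $K_\nu\to K$ in $C^3$. Every sequence of solutions $u_\nu$ of $(\mathcal N_{K_\nu})$ with bounded energy has a subsequence which converges in $C^2$ to a solution of $(\mathcal N_K)$.*

**Proof.** We omit the index $\nu$ from the functions and parameters. By [St], along a subsequence,
$$u=\omega+\sum_{i=1}^qK(a_i)^{-\kappa/2}\delta_i+o(1)\quad\text{in }H^1 .$$
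Here $\omega$ is zero or a solution, $\delta_i=\delta_{a_i,\lambda_i}$ with $\lambda_i\to\infty$, and
$$\varepsilon_{ij}=\Big(\frac{\lambda_i}{\lambda_j}+\frac{\lambda_j}{\lambda_i}+\frac{\lambda_i\lambda_j}2(1-\cos d(a_i,a_j))\Big)^{-\kappa}\to0\qquad(i\neq j).$$
If $q=0$, elliptic regularity gives convergence in $C^2$, and $\omega\ne0$ by the Sobolev inequality. Suppose that $q\ge1$.

*Decomposition.* Let $N_0=\ker I_K''(\omega)$. If $\omega\ne0$, the implicit function theorem gives, for small $\xi\in N_0$, a positive function $\bar\omega(\xi)\in\omega+\xi+N_0^\perp$, close to $\omega$ in $C^2$, with $\nabla I_{K_\nu}(\bar\omega)\in N_0$. If $\omega=0$, we take $\bar\omega=0$. By [BC1, Proposition 7] we can write
$$u=\bar\omega(\xi)+\Sigma+v,\qquad\Sigma=\sum\alpha_i\delta_i,$$
with $v$ orthogonal to the $\delta_i$ and their derivatives. The projection of $v$ onto $N_0$ is $-\xi+o(1)$. By Brouwer's theorem it vanishes for some $\xi=o(1)$, which we choose. Then $v\to0$ and $\alpha_i^{p-1}K(a_i)\to1$.

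The Hessian at $U=\bar\omega+\Sigma$ is uniformly invertible on the subspace defined by these orthogonality conditions. As in [ABE1, Section 2], $\|v\|$ is therefore controlled by the gradient at $U$ on this subspace:
$$\|v\|\le CR,\qquad R=A+\sum_i\lambda_i^{-2}+\sum_{i\neq j}\varepsilon_{ij}^{p/2}|\log\varepsilon_{ij}|,\qquad A=\sum_i\frac{|\nabla K_\nu(a_i)|}{\lambda_i}.$$
The interaction with $\bar\omega$ contributes $O(\lambda_i^{-(n+2)/4}\log\lambda_i)$ to this gradient, which is $o(\lambda_i^{-2})$ because $n\ge7$.

*Balancing conditions.* Order the bubbles so that $\lambda_1\le\dots\le\lambda_q$, and put $\varepsilon=\sum_{i\ne j}\varepsilon_{ij}$. We test the equation with $\varphi=\lambda_i\partial_{\lambda_i}\delta_i$ or $\varphi=\lambda_i^{-1}\partial_{a_i}\delta_i$. In both cases $|\varphi|\le C\delta_i$ and $\int\delta_i^{p-1}\varphi v=0$. So the terms linear in $v$ are $O(R\|v\|)$, and the remainder is $O(\int U^{p-1}v^2)$. The terms containing $\bar\omega$ but not $v$ are $O(\int(\Sigma+\Sigma^p))=O(\lambda_1^{-\kappa})$. Hence
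$$\langle\nabla I_{K_\nu}(\Sigma),\varphi\rangle=O(A^2)+o(\lambda_1^{-2}+\varepsilon).$$
We now use the expansions of the gradient at a sum of bubbles [Ba1]; see also [ABE1, Section 3]. The derivatives in $a_i$ give
$$A=O(\lambda_1^{-2}+\varepsilon).\tag{5.3}$$
The derivatives in $\lambda_i$ then give, with positive dimensional constants $b_1,b_2$,
$$b_1\alpha_i^p\frac{\Delta K_\nu(a_i)}{\lambda_i^2}-b_2\sum_{j\ne i}\alpha_j\lambda_i\frac{\partial\varepsilon_{ij}}{\partial\lambda_i}=o(\lambda_1^{-2}+\varepsilon).\tag{5.4}$$

*Conclusion.* For $i>j$, direct differentiation shows that
$$-\lambda_i\partial_{\lambda_i}\varepsilon_{ij}\ge\frac\kappa2\varepsilon_{ij},\qquad-\lambda_i\partial_{\lambda_i}\varepsilon_{ij}-\lambda_j\partial_{\lambda_j}\varepsilon_{ij}\ge0 .$$
Multiplying (5.4) by $2^i\alpha_i$ and summing over $i\ge i_0$, we get
$$\sum_{i\ge i_0}\sum_{j\ne i}\varepsilon_{ij}\le C\lambda_{i_0}^{-2}+o(\lambda_1^{-2}+\varepsilon).\tag{5.5}$$
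With $i_0=1$, this and (5.3) give $\varepsilon+A=O(\lambda_1^{-2})$.

Passing to a subsequence, let $i_0$ now be the first index with $\lambda_{i_0}/\lambda_1\to\infty$, or $q+1$ if there is none. By (5.5), $\varepsilon_{ij}=o(\lambda_1^{-2})$ if $\max(i,j)\ge i_0$. For $i<i_0$, the bound on $A$ and (H1) put $a_i$ within $O(\lambda_1^{-1})$ of a critical point of $K_\nu$. Two such indices cannot share a critical point, because $\varepsilon_{ij}\to0$. For them, then, $\varepsilon_{ij}=O(\lambda_1^{2-n})$.

Altogether $\varepsilon=o(\lambda_1^{-2})$. Now (5.4) with $i=1$ gives $\Delta K_\nu(a_1)\to0$, while $a_1$ tends to a critical point of $K$. This contradicts (H1). ∎

**Proof of Proposition 5.1 in the general case.** Let $\bar E=(k+2)c(y)$, and let $O$ be a ball whose closure contains no critical point of $K$. By unique continuation, a nonzero element of the kernel of the linearized equation at a solution $u$ cannot vanish on $O$. By Lemma 5.2, the solutions with energy at most $\bar E$ form a compact set. Hence there are finitely many $h_l\in C_c^\infty(O)$ such that, at each of these solutions, the functions $h_lu^p$ span the cokernel of the linearized operator. We may take $h_l\ge0$, since every test function is a difference of two nonnegative ones.

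Consider the curvatures $K+\sum\xi_lh_l$ for small $\xi$. By Lemma 5.2, their solutions with energy at most $\bar E$ stay close to this compact set. By Sard's theorem they are all non-degenerate for almost every small $\xi$, and then they are finite in number. Taking $\xi_l>0$, we obtain a sequence $K_\nu\to K$ which satisfies (B), with $K_\nu\ge K$ and $K_\nu=K$ outside $O$.

For large $\nu$, the set $\mathcal K^\infty$, the values of $c$ on it, and $c_0$ are the same for $K_\nu$ as for $K$. The cycle $\partial W$ is still born at $y$. Conditions (3.2) and (5.1) persist, because $I_{K_\nu}\le I_K$. The non-degenerate case provides a pair $(\omega_\nu,S_\nu)$ for $K_\nu$ with energy in $[k\,c(y),k\,c(y)+D]$. By Lemma 5.2, a subsequence converges to a pair for $K$ with energy in the same interval. ∎

**Proof of Theorem 1.4.** Choose $W$ with $D:=N(\max_Wc-c(y))<c_0$, and take $\bar s$ large. By Lemmas 2.1 and 3.5, condition (5.1) holds for every $k\le N$. Since also $0\in\mathcal E$, the set $\mathcal E$ meets each of the $N+1$ disjoint intervals $[k\,c(y),k\,c(y)+D]$, $0\le k\le N$. If there are $\nu$ solutions, there are $2^m(\nu+1)$ pairs. Hence $2^m(\nu+1)\ge N+1$. ∎

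For Theorem 1.3 we need (5.1) with $D$ independent of $k$.

**Lemma 5.3.** *Let $Z$ be born at $y$, and let $D$ be $S_n/n$ times the left side of (1.1). Put $\theta=n/(n-2)$ and $\bar s=(\theta/K(y))^{\kappa/2}$. If $u_i=s_i\delta_{a_i,\lambda_i}$ with $0\le s_i\le\bar s$, $a_i\in\operatorname{supp}Z$ and $\lambda_i\ge1$, then for every $k$*
$$I_K(u_1\oplus\dots\oplus u_k)\le\sum_{i=1}^kI_{K(y)}(u_i)+D\le k\,c(y)+D .$$
*Here $I_{K(y)}$ is the functional with constant curvature $K(y)$.*

**Proof.** The expression
$$2+(\lambda^2-1)(1-\cos d)=(1+\cos d)+\lambda^2(1-\cos d)$$
is nondecreasing in $d\in[0,\pi]$, and is at least $2\lambda\sin d$. Since $S_n=(n(n-2)/4)^{n/2}|\mathbb S^n|$, it follows that $u_i\le M$, where
$$M^{p+1}=\Big(\frac\theta{K(y)}\Big)^{n/2}\frac{S_n}{|\mathbb S^n|}\,d_Z^{-n}.$$
Let $u=u_1\oplus\dots\oplus u_k$ and $b=K/K(y)$. By Lemma 2.1,
$$I_K(u)\le\sum_iI_{K(y)}(u_i)+\frac{K(y)}{p+1}\int\Big(\sum_iu_i^{p+1}-b\,u^{p+1}\Big).$$
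The integrand is nonpositive where $b\ge1$. At a point where $b<1$, the value of $M$ is finite, and we put $\xi=u^2/M^2$. Since $p+1=2\theta$ and $u_i\le\min(u,M)$, the integrand is at most
$$M^{p+1}\big(\min(\xi^\theta,\xi)-b\,\xi^\theta\big).$$
The last factor increases on $[0,1]$. For $\xi\ge1$, we use $\theta=1+1/\kappa$ and the inequality $1-s^{1/\kappa}\le(s^{-1}-1)/\kappa$ with $s=b^\kappa\xi$. This gives
$$\xi-b\,\xi^\theta=\xi\big(1-(b^\kappa\xi)^{1/\kappa}\big)\le\frac{b^{-\kappa}-\xi}\kappa\le\frac{b^{-\kappa}-1}\kappa .$$
As $(p+1)\kappa=n$, the integral term is at most
$$\frac{K(y)}n\int_{\{b<1\}}M^{p+1}(b^{-\kappa}-1)=D .$$
Finally $I_{K(y)}(u_i)\le c(y)$ for each $i$. ∎

**Proof of Theorem 1.3.** Let $W$ be the cone over $Z$ with vertex at the centre of $B$. Take $\bar s$ and $D$ as in Lemma 5.3. Condition (1.1) says that $D<c_0$. Since $I_{K(y)}(\bar s\delta_\zeta)=0$, Lemma 5.3 with $k=1$ gives $I_K(\bar s\delta_{t\zeta})\le D<c(y)$ for $\zeta\in\operatorname{supp}W$. This is (3.2). The same lemma gives (5.1) for every $k$.

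By Proposition 5.1, for each $k\ge1$ there is a pair $(u_k,S_k)$ with
$$k\,c(y)\le I_K(u_k)+\sum_{y'\in S_k}c(y')\le k\,c(y)+D .$$
For large $k$ this forces $u_k\neq0$. So $u_k$ is a solution, and it satisfies the stated bounds. ∎

**Proof of Corollary 1.5 (ii).** Composing $K$ with a conformal diffeomorphism preserves (H1) and the number of solutions. The measure $|y-y'|^n|x-y|^{-n}|x-y'|^{-n}dx$ is carried to the corresponding measure for the transformed points. We may therefore assume that $y'=-y$. For $Z=y+y'$ the density of this measure is then $d_Z^{-n}$, and Theorem 1.3 applies. ∎

## References

[ABE1] M. Ahmedou, M. Ben Ayed, K. El Mehdi, *Nirenberg problem on high dimensional spheres: blow up with residual mass phenomenon*, arXiv:2404.13341.

[ABE2] M. Ahmedou, M. Ben Ayed, K. El Mehdi, *On the Nirenberg problem on spheres: arbitrarily many solutions in a perturbative setting*, arXiv:2407.18622.

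[AB] T. Aubin, A. Bahri, *Méthodes de topologie algébrique pour le problème de la courbure scalaire prescrite*, J. Math. Pures Appl. 76 (1997).

[Ba1] A. Bahri, *Critical points at infinity in some variational problems*, Pitman Res. Notes Math. 182, Longman, 1989.

[Ba2] A. Bahri, *An invariant for Yamabe-type flows with applications to scalar-curvature problems in high dimension*, Duke Math. J. 81 (1996).

[BC1] A. Bahri, J.-M. Coron, *On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain*, Comm. Pure Appl. Math. 41 (1988).

[BC2] A. Bahri, J.-M. Coron, *The scalar-curvature problem on the standard three-dimensional sphere*, J. Funct. Anal. 95 (1991).

[BCCH] M. Ben Ayed, Y. Chen, H. Chtioui, M. Hammami, *On the prescribed scalar curvature problem on 4-manifolds*, Duke Math. J. 84 (1996).

[BBL] R. Benguria, H. Brezis, E. H. Lieb, *The Thomas–Fermi–von Weizsäcker theory of atoms and molecules*, Comm. Math. Phys. 79 (1981).

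[Bi] G. Bianchi, *Non-existence and symmetry of solutions to the scalar curvature equation*, Comm. Partial Differential Equations 21 (1996).

[BV] M.-F. Bidaut-Véron, L. Véron, *Nonlinear elliptic equations on compact Riemannian manifolds and asymptotics of Emden equations*, Invent. Math. 106 (1991).

[Ca] H. Cartan, *Algèbres d'Eilenberg–Mac Lane et homotopie*, Séminaire Henri Cartan 7 (1954/55).

[CY] S.-Y. A. Chang, P. Yang, *A perturbation result in prescribing scalar curvature on $S^n$*, Duke Math. J. 64 (1991).

[CL] C.-C. Chen, C.-S. Lin, *Blowing up with infinite energy of conformal metrics on $S^n$*, Comm. Partial Differential Equations 24 (1999).

[CX] X. Chen, X. Xu, *The scalar curvature flow on $S^n$ — perturbation theorem revisited*, Invent. Math. 187 (2012).

[KW] J. Kazdan, F. Warner, *Existence and conformal deformation of metrics with prescribed Gaussian and scalar curvatures*, Ann. of Math. 101 (1975).

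[Li] Y. Y. Li, *Prescribing scalar curvature on $S^n$ and related problems, Part II*, Comm. Pure Appl. Math. 49 (1996).

[MM1] A. Malchiodi, M. Mayer, *Prescribing Morse scalar curvatures: subcritical blowing-up solutions*, J. Differential Equations 268 (2020); arXiv:1812.09461.

[MM2] A. Malchiodi, M. Mayer, *Prescribing Morse scalar curvatures: pinching and Morse theory*, Comm. Pure Appl. Math. 76 (2023); arXiv:1909.03190.

[Sh] E. Shelukhin, *On the Hofer–Zehnder conjecture*, Ann. of Math. 195 (2022).

[St] M. Struwe, *A global compactness result for elliptic boundary value problems involving limiting nonlinearities*, Math. Z. 187 (1984).

[WY] J. Wei, S. Yan, *Infinitely many solutions for the prescribed scalar curvature problem on $\mathbb S^N$*, J. Funct. Anal. 258 (2010).
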